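\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]

\newcommand{\finishproof}{\hfill $\Box$ \vspace{3mm}}
\newcommand{\head}[1]{\vspace{0.2cm}\noindent\textit{#1:}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\St}{{\mathcal S}}
\newcommand{\id}{{\rm Id}}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\im}{\mathop{\rm Im}\nolimits}
\newcommand{\re}{\mathop{\rm Re}\nolimits}
\newcommand{\Iso}{\mathop{\rm Iso}\nolimits}
\newcommand{\Per}{\mathop{\rm Per}\nolimits}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
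\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}

\begin{document}

\title{On global actions and Birkhoff coordinates for the focusing NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that the actions of the focusing NLS equation on the circle extend continuously from a neighborhood of zero to all of $L^2$, and that they identify the space of periodic spectra with the positive cone of $l^1$. On an open dense set of full measure they belong to a single system of real analytic Birkhoff coordinates.
\end{abstract}

\section{Introduction}\label{sec:introduction}
The subject of this paper is the decomposition of phase space into the isospectral sets of the Zakharov-Shabat operator
\[
L(u):=i\begin{pmatrix}1&0\\0&-1\end{pmatrix}\partial_x-i\begin{pmatrix}0&u\\ \bar u&0\end{pmatrix},
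\]
the Lax operator of the focusing nonlinear Schr\"odinger equation
\begin{equation}\label{e:nls}
iu_t=-u_{xx}-2|u|^2u,\qquad x\in\T:=\R/\Z .
\end{equation}
The potential $u$ lies in $L^2=L^2(\T,\C)$, regarded as a real Hilbert space with symplectic form $\Omega(v,w)=2\im\int_0^1\bar vw\,dx$. The Hamiltonian vector field of $F$ is $X_F=-i\,\partial F/\partial\bar u$, and \eqref{e:nls} has the Hamiltonian $H=\int_0^1(|u_x|^2-|u|^4)\,dx$. The Fourier transform carries $\Omega$ to $l^2=l^2(\Z,\C)$, and the Sobolev space $H^N$ to a space denoted by $h^N$.

Let $\De(\la,u)$ be the discriminant of $L(u)$. By {\em eigenvalues} we mean the periodic and anti-periodic ones, that is, the zeroes of $\De^2-4$ with their multiplicities. They determine, and are determined by, the curve
\[
w^2=\De(\la,u)^2-4 .
\]
Write $\Iso(u)$ for the set of potentials with the same eigenvalues as $u$. Let $\Sigma$ be the space of all spectra, with the quotient topology of the projection $L^2\to\Sigma$, $u\mapsto[u]$.

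For small $u$, each disk $D_n:=\{|\la+n\pi|<\pi/4\}$ contains two eigenvalues, and the actions of \eqref{e:nls} are
\begin{equation}\label{e:classical}
\frac1{\pi i}\oint_{\partial D_n}p\,d\la ,\qquad n\in\Z,
\end{equation}
where $p$ is the branch of $\arccos(\De/2)$ close to $\la$. As $u$ grows, eigenvalues leave these disks, wind around each other and collide. There is then no preferred system of cycles on the curve, and \eqref{e:nls} has homoclinic solutions. We prove that the actions can nevertheless be continued to the whole phase space, and that they parametrize the spectra. Let $l^1_+$ be the cone of non-negative sequences in $l^1(\Z,\R)$.

\begin{Th}\label{Th:actions}
There is a continuous map $I=(I_n)_{n\in\Z}:L^2\to l^1_+$ with the following properties.
\begin{itemize}
\item[(A1)] $I$ is proper and onto, and its fibers are the isospectral sets. It induces a homeomorphism $\Sigma\to l^1_+$.
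\item[(A2)] $\sum_nI_n(u)=\|u\|^2$.
\item[(A3)] $I_n(u)$ equals \eqref{e:classical} for all $n$ if $u$ is small, and for all sufficiently large $|n|$ if $u$ is arbitrary. In particular, $I(u)$ has finite support if and only if $u$ is a finite gap potential, i.e., has finitely many simple eigenvalues.
\end{itemize}
\end{Th}

Call a subset of $L^2$ {\em thin} if it is covered by countably many zero sets of real analytic functions, each defined and not identically zero on an open ball. A thin set is meager in every $H^N$ and is a null set for every Gaussian measure with full support in $L^2$ (see Section \ref{sec:liouville}).

\begin{Th}\label{Th:birkhoff}
There is a connected open set $\OO\subseteq L^2$ with thin complement, which is a union of isospectral sets and contains zero and every $u$ for which the numbers $I_n(u)$ are rationally independent, and there is a real analytic diffeomorphism
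\[
\Phi=(\Phi_n)_{n\in\Z}:\OO\to\OO':=\{z\in l^2\,|\,(|z_n|^2)_{n\in\Z}\in I(\OO)\}
\]
onto an open, dense, star-shaped subset of $l^2$, such that the following holds.
\begin{itemize}
\item[(B1)] $\Phi$ is symplectic, $|\Phi_n|^2=I_n$, and $d_0\Phi$ is the Fourier transform.
\item[(B2)] For every integer $N\ge1$, $\Phi$ restricts to a real analytic diffeomorphism $\OO\cap H^N\to\OO'\cap h^N$.
\item[(B3)] $H\circ\Phi^{-1}$ depends only on the $|z_n|^2$. The solution of \eqref{e:nls} with initial value $u\in\OO$ stays in $\OO$ and satisfies $\Phi_n(u(t))=e^{-i\omega_nt}\Phi_n(u)$, with real frequencies $\omega_n$ depending only on $I(u)$.
\end{itemize}
\end{Th}

An exceptional set cannot be avoided. By (B3) all solutions in $\OO$ are almost periodic, whereas homoclinic solutions (see \cite{LM}) are not; see also \cite{KT3}. Outside $\OO$ we construct actions but no angles, and we do not claim that $\OO$ is maximal.

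\head{Applications} Theorem \ref{Th:actions} solves an inverse problem for the non-selfadjoint operator $L(u)$: every summable sequence of non-negative numbers is the sequence of actions of exactly one spectrum. No assumption is made on the multiplicities of the eigenvalues. By Theorem \ref{Th:birkhoff}, for $u\in\OO$ the whole set $\Iso(u)$ is one torus. In particular it is connected. Moreover, one canonical change of variables linearizes \eqref{e:nls} for almost all Gaussian initial data, whatever their size.

\vspace{0.2cm}

The proofs are organized as follows. Section \ref{sec:ZS} contains the spectral preliminaries. In Section \ref{sec:local} we show that, away from collisions of eigenvalues, any system of cycles generates an action of an infinite dimensional torus. In Section \ref{sec:liouville} we average the radial vector field over this action. The resulting vector field $Z$ does not depend on the cycles, and its flow multiplies all local actions by $e^t$. Section \ref{sec:rigidity} contains the main step: near an arbitrary spectrum, however singular, certain piecewise defined periods of $p\,d\la$ are continuous and determine the spectrum. In Section \ref{sec:flow} we deduce that non-resonant orbits of $Z$ never reach a collision, and that $Z$ induces a continuous flow on all of $\Sigma$. In Section \ref{sec:proofs}, $I$ and $\Phi$ are obtained by following these flows back to zero.

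\head{Related results} The defocusing NLS equation has Birkhoff coordinates on all of $L^2$, see \cite{GKP}; action integrals of the type \eqref{e:classical} go back to \cite{FM}. For the focusing equation the known results are local. Kappeler, Lohrmann, Topalov and Zung \cite{KLTZ} treat a neighborhood of zero. To reach large potentials, Kappeler, Lohrmann and Topalov constructed normalized differentials \cite{KLT1} (see also \cite{KT1}) and studied generic spectra \cite{KLT2}. On this basis Kappeler and Topalov \cite{KT2} obtained Birkhoff coordinates near a connected component of the isospectral set of a potential with simple spectrum. The paper \cite{KLT1} is our point of departure. Its differentials play the role of the derivatives of $p\,d\la$ with respect to local actions, and Proposition \ref{Prop:rigidity} is a nonlinear counterpart of the non-degeneracy of periods on which their construction rests. Spaces of periodic spectral curves are described by other parameters in \cite{GS}. For the Heisenberg ferromagnet, the continuation of actions to large amplitude is discussed in \cite{BBG}, mainly in genus one.

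Several of our tools have a history. Flowing along an invariant Euler or Liouville vector field is used in \cite{KaT,KaZ} to linearize globally defined group actions in finite dimensions. In two degrees of freedom, continuous global actions in the presence of focus-focus points appear in \cite{VN}. Section \ref{sec:rigidity} is modelled on the theorem of Hubbard and Masur \cite{HM} and on Wolf's approach to it by maps to trees \cite{Wo}. Lemma \ref{Lem:periodic} uses the classical factorization method (see \cite{FT}), and Lemma \ref{Lem:F} is a variant of the conservation laws in \cite{KVZ}.

\section{Zakharov-Shabat operator}\label{sec:ZS}
The equation $L(u)f=\la f$ reads $f_x=Uf$, where
\[
U=\la J+Q,\qquad J=\begin{pmatrix}-i&0\\0&i\end{pmatrix},\qquad Q=\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix}.
\]
Let $M(x,\la)$ be its transfer matrix from $x$ to $x+1$. Then $M$ is periodic in $x$, $M_x=[U,M]$, $\det M=1$, and $\De=\tr M$. Replacing $\bar u$ by an independent function gives the complexification $L^2_c$ of $L^2$.

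Items (i)--(iv) below are standard, see \cite{GKP} and \cite[Section 2]{KLT2}. For (v) see \cite[Theorem 1.2]{KT2}.

\begin{Prop}\label{Prop:known}
\begin{itemize}
\item[(i)] $M$ is analytic on $\C\times L^2_c$ with values in the periodic $H^1$ matrices. One has $\de\De=\int_0^1\tr(M\,\de Q)\,dx$ and $\partial_\la\De=\int_0^1\tr(MJ)\,dx$. The functions $\De(\la,\cdot)$, $\la\in\C$, Poisson commute.
\item[(ii)] $\De(\la,\cdot)$ is weakly sequentially continuous. On bounded subsets of $L^2_c$, $e^{-|\im\la|}\De(\la,\cdot)$ is bounded and Lipschitz, uniformly in $\la$. For each potential, $\De=2\cos\la+o(e^{|\im\la|})$ as $|\la|\to\infty$. The spectrum determines $\De$.
\item[(iii)] Each point of $L^2_c$ has a neighborhood on which, for some $N_0$, every $D_n$ with $|n|>N_0$ contains exactly two eigenvalues $\la_n^\pm$, the remaining $4N_0+2$ eigenvalues lie in $\{|\la|<(N_0+\frac14)\pi\}$, and $\sum_{|n|>N_0}|\la_n^\pm+n\pi|^2$ is bounded.
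\item[(iv)] If $u\in L^2$ then $\De(\R)\subseteq[-2,2]$. Thus the spectrum is invariant under conjugation and real eigenvalues have even multiplicity.
\item[(v)] The potentials with simple spectrum are dense in $L^2$.
\end{itemize}
\end{Prop}

We also use that \eqref{e:nls} defines a continuous flow on $L^2$ which preserves $H^2$ (\cite{Bo}), that this flow preserves $\De$, and that for smooth potentials $H$ is determined by $\De$ (\cite{FT,GKP}).

\head{Space of spectra} For $\ka\ge1$ put
\[
F_\ka(u):=\|u\|^2+\frac{\ka}{\sinh\ka}\big(\re\De(i\ka,u)-2\cosh\ka\big),
\]
and let $R(u):=u/2$ be the radial vector field.

\begin{Lemma}\label{Lem:F}
There is an absolute constant $C$ such that for $\ka\ge\max(1,\|u\|^2)$,
\[
\Big|F_\ka(u)-\sum_n\frac{\pi^2n^2}{\ka^2+\pi^2n^2}|\hat u_n|^2\Big|+\big|(RF_\ka)(u)-F_\ka(u)\big|\le C\,\frac{\|u\|^4}{\ka}.
\]
\end{Lemma}
{\em Proof.} Expand $\De(i\ka,u)$ in iterated integrals. Only even degrees occur. The term of degree $0$ is $2\cosh\ka$, and the term of degree $2$ is
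\[
-e^\ka\int_0^1\!\!\int_0^1\bar u(x)u(x+s)e^{-2\ka s}\,ds\,dx=-\sinh\ka\sum_n\frac{|\hat u_n|^2}{\ka-\pi in}.
\]
In the term of degree $2m$, pair each factor $\bar u$ with the cyclically next factor $u$. This bounds the term by
\[
2e^\ka\Big(\int_0^1\!\!\int_0^1|u(x)u(x+s)|e^{-2\ka s}\,ds\,dx\Big)^m\le2e^\ka\Big(\frac{\|u\|^2}{2\ka}\Big)^m .
\]
As $R$ multiplies this term by $m$, summation over $m\ge2$ gives the claim.
\finishproof

In particular $F_\ka(u)\to0$ as $\ka\to\infty$. Hence $\|u\|$ and $F_\ka(u)$ depend only on $[u]$. Equip $\Sigma$ with the metric
\[
\big|\|u\|-\|v\|\big|+\sup_{\la\in\C}e^{-|\im\la|}|\De(\la,u)-\De(\la,v)| .
\]

\begin{Lemma}\label{Lem:proper}
The projection $L^2\to\Sigma$ is continuous and proper for this metric. Hence the metric defines the quotient topology, $\Iso(u)$ is compact, and every neighborhood of $\Iso(u)$ contains an open one which is a union of isospectral sets.
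\end{Lemma}
{\em Proof.} Continuity follows from Proposition \ref{Prop:known} (ii). If $[u_j]\to[u]$, a subsequence of $(u_j)$ converges weakly to some $v$, and $v\in\Iso(u)$. Since $\|v\|=\|u\|=\lim\|u_j\|$, the convergence is strong.
\finishproof

\head{Quasi-momentum} The equation $2\cos p=\De$ defines a multivalued function $p(\la)$. It is determined up to $p\mapsto\pm p+2\pi k$, is real on $\R$, and is branched only at eigenvalues. Near an eigenvalue at which $\De=2\epsilon$, $\epsilon=\pm1$, the function
\begin{equation}\label{e:q}
q:=\big(\arccos(\epsilon\De/2)\big)^2
\end{equation}
is holomorphic and has the same zeroes as $\De^2-4$. Here $(\arccos w)^2$ is the branch which is holomorphic on $\C\setminus(-\infty,-1]$ and vanishes at $1$. The branches of $p$ are $k\pi\pm\sqrt q$ with $(-1)^k=\epsilon$.

Let $K\subseteq L^2$ be compact and $\ep>0$. By Proposition \ref{Prop:known} (ii) there are $N_0$ and a complex neighborhood of $K$ on which, with $\epsilon=(-1)^n$,
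\begin{equation}\label{e:tail_q}
|q-(\la+n\pi)^2|<\ep\qquad\mbox{for}\quad|\la+n\pi|\le\pi/2,\quad|n|>N_0 .
\end{equation}
For $K=\{0\}$ one can include all $n$. If $\ep$ is small, $q=(\la-\la_n^+)(\la-\la_n^-)g_n^2$ with $g_n$ holomorphic and close to $1$ on $D_n$. Put $\ga_n=\la_n^+-\la_n^-$ and $\tau_n=(\la_n^++\la_n^-)/2$. Collapsing the contour onto $[\la_n^-,\la_n^+]$ gives
\begin{equation}\label{e:tail_action}
\frac1{\pi i}\oint_{\partial D_n}p\,d\la=-\frac{\ga_n^2}{2\pi}\int_{-1}^1\sqrt{1-s^2}\;g_n(\tau_n+s\ga_n/2)\,ds .
\end{equation}
The same formula holds for a small circle around any double eigenvalue and for all nearby potentials, with $g_n$ close to a non-zero constant.

\section{Local actions}\label{sec:local}
Following \cite{KLT2}, call $u\in L^2$ and its spectrum {\em standard} if the real eigenvalues are double and the others are simple. The set $\St$ of standard potentials is open and contains zero.

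Fix $u_0\in\St$. We choose disjoint smooth Jordan curves $\Ga_n$, $n\in\Z$, symmetric about $\R$, each enclosing one conjugate pair of eigenvalues or one real double eigenvalue. For large $|n|$ take $\Ga_n=\partial D_n$. Around each remaining real eigenvalue take a small circle. Join the remaining eigenvalues in the upper half-plane to $\R$ by disjoint arcs $\al_n$ which avoid these disks, and let $\Ga_n$ closely surround $\al_n\cup\bar\al_n$. A branch of $p$ continued from $\R$ along $\al_n$ and along $\bar\al_n$ takes the same value $k\pi$ at both ends. A turn around either end replaces $p$ by $2k\pi-p$. So $p$ has a single valued branch on each $\Ga_n$. We fix one, close to $\la$ for large $|n|$, and define the {\em local actions}
\[
a_n:=\frac1{\pi i}\oint_{\Ga_n}p\,d\la .
\]
By Lemma \ref{Lem:proper}, \eqref{e:tail_action} and Proposition \ref{Prop:known} (iii), there are $\de>0$ and an open union of isospectral sets $\W$, with $u_0\in\W\subseteq\St$, such that
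\begin{equation}\label{e:l1}
\begin{array}{c}
\mbox{the $a_n$ are analytic and $\sum_n|a_n|$ is bounded}\\
\mbox{on the $\de$-neighborhood of $\W$ in $L^2_c$.}
\end{array}
\end{equation}
For $u\in\W$ let $\al_n$ be an arc inside $\Ga_n$ from $\R$ to the eigenvalue $E_n$ with $\im E_n\ge0$; it is a point if $E_n$ is real. Collapsing $\Ga_n$ onto the {\em cut} $\al_n\cup\bar\al_n$ gives
\begin{equation}\label{e:collapse}
a_n(u)=\pm\frac4\pi\im\int_{\al_n}\big(p-p(E_n)\big)\,d\la .
\end{equation}

\head{Periods} For $u\in\St$ let $\Per(u)\subseteq\R$ be the additive group generated by all numbers
\[
\frac4\pi\im\int_\ga\big(p-p(E)\big)\,d\la .
\]
Here $\ga$ is a path from a real point to an eigenvalue $E$, meeting no eigenvalue before its end, and $p$ is any continuous branch along $\ga$. Let $\La_u$ be the group of germs at $u$ of real analytic functions $F$ such that $F(v)\in\Per(v)$ for all $v$ near $u$. Neither group involves a choice of contours.

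\begin{Lemma}\label{Lem:periods}
For $u\in\W$, the group $\Per(u)$ is generated by the numbers $a_n(u)$, and $\La_u$ is generated by the germs of the $a_n$. In particular both groups are countable.
\end{Lemma}
{\em Proof.} By \eqref{e:collapse}, $a_n(u)\in\Per(u)$. Let $\Pi$ be the group generated by the numbers $\frac\pi4a_n(u)$. Outside the cuts choose a single valued branch $p_0$ and a primitive $h_0$ of $\im(p_0\,d\la)$ which vanishes at some real point. Then $h_0$ is constant on real intervals between cuts, and it changes by $\pm\frac\pi2a_n$ around either half of the $n$-th cut. So $h_0$ is well defined modulo $2\Pi$ and vanishes on $\R$ modulo $2\Pi$. Consider the pairs
\[
(p,h)=\big(\epsilon p_0+2\pi k,\ \epsilon h_0+2\pi k\im\la\big),\qquad\epsilon=\pm1,\ k\in\Z,
\]
with $h$ taken modulo $2\Pi$. By \eqref{e:collapse}, each of them satisfies $h(E)-p(E)\im E\in\Pi$ at every eigenvalue $E$. Continuation across a cut with end point $E$ turns $(p,h)$ into
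\[
\big(2p(E)-p,\ -h+2p(E)\im\la+2(h(E)-p(E)\im E)\big),
\]
which is again such a pair. Hence $\im\int_\ga(p-p(E))\,d\la\in\Pi$ for every path $\ga$ as above. This proves the first claim.

If $F\in\La_u$, a small ball around $u$ is covered by the countably many closed sets $\{F=\sum k_na_n\}$, where $k$ is a finitely supported integer sequence. By Baire's theorem one of them has an interior point, and by analyticity it is the whole ball.
\finishproof

\head{Flows of the actions} Let $\Ga$ be a finite union of disjoint Jordan curves which avoid the spectrum and carry a branch of $p$, and let $a=\frac1{\pi i}\oint_\Ga p\,d\la$. Near $\Ga$ put
\[
P:=\frac{M-\cos p\cdot\id}{\sin p},\qquad\mbox{so that}\quad\tr P=0,\quad P^2=-\id,\quad P_x=[U,P].
\]
For $\la\notin\Ga$ define
\[
A(x,\la):=\frac1{4\pi i}\oint_\Ga\frac{P(x,\mu)}{\mu-\la}\,d\mu,
\]
and write $A=A_1\la^{-1}+A_2\la^{-2}+\dots$ near infinity. Proposition \ref{Prop:known} (i) gives $\de p=-\frac12\int\tr(P\,\de Q)\,dx$ and $\partial_\la p=-\frac12\int\tr(PJ)\,dx$. The first formula shows that $X_a$ is given by
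\begin{equation}\label{e:lax}
Q_t=[A_1,J]=A_x-[U,A]\qquad(\la\notin\Ga).
\end{equation}
Since $\oint p\,d\la=-\oint\la\,\partial_\la p\,d\la$, we also obtain
\begin{equation}\label{e:traces}
Ra=\int_0^1\tr(A_1Q)\,dx,\qquad a=-2\int_0^1\tr(A_2J)\,dx .
\end{equation}
The restrictions $A_{in}$, $A_{out}$ of $A$ to the two sides of a component of $\Ga$ extend holomorphically a little across it, and $A_{in}-A_{out}=P/2$.

The flows of the $a_n$ commute and preserve $\De$. They are complete on $\W$, since isospectral sets are compact.

\begin{Lemma}\label{Lem:periodic}
The flow of $a_n$ on $\W$ is $2\pi$-periodic, and the mean of $Ra_n$ along an orbit equals $a_n$.
\end{Lemma}
{\em Proof.} Take $\Ga=\Ga_n$ and an orbit $Q(t)$. For $A=A_{in}$ and $A=A_{out}$ solve $G_t=AG$, $G|_{t=0}=\id$, and call the solutions $G_{in}$ and $G_{out}$. They are periodic in $x$ and holomorphic in $\la$, and $G_{out}=\id+G_1\la^{-1}+G_2\la^{-2}+\dots$ near infinity. By \eqref{e:lax}, $Y:=G_x+GU(0)-U(t)G$ satisfies $Y_t=AY$ and vanishes at $t=0$. So $Y=0$. It follows that $P(t)=GP(0)G^{-1}$ and
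\begin{equation}\label{e:Q(t)}
Q(t)=Q(0)+[G_1,J].
\end{equation}
Near $\Ga$ we get $\partial_t(G_{out}^{-1}G_{in})=\frac12P(0)\,G_{out}^{-1}G_{in}$, so that $G_{in}=G_{out}\exp(tP(0)/2)$. At $t=2\pi$ this says $G_{in}=-G_{out}$. Thus $G_{out}(2\pi)$ is entire, and it equals $\id$ by Liouville's theorem. By \eqref{e:Q(t)}, $Q(2\pi)=Q(0)$.

Next, $A_1=\dot G_1$ and $A_2=\dot G_2-\dot G_1G_1$, where the dot is $\partial_t$. Both $G_1$ and $G_2$ vanish at $t=0$ and $t=2\pi$. With \eqref{e:Q(t)} this gives
\begin{eqnarray*}
\int_0^{2\pi}\tr(A_1Q)\,dt&=&\int_0^{2\pi}\tr\big((\dot G_1G_1-G_1\dot G_1)J\big)\,dt\\
&=&2\int_0^{2\pi}\tr(\dot G_1G_1J)\,dt\ =\ -2\int_0^{2\pi}\tr(A_2J)\,dt .
\end{eqnarray*}
Integrate in $x$ and use \eqref{e:traces}.
\finishproof

Let $\T^\infty=(\R/2\pi\Z)^\Z$, with the product topology and Haar measure $d\theta$.

\begin{Prop}\label{Prop:torus}
The flows of the $a_n$ extend to a continuous action $(\theta,u)\mapsto\theta\cdot u$ of $\T^\infty$ on $\W$ by symplectic maps preserving $\De$. For some $r>0$ these maps extend analytically to the $r$-neighborhood of $\W$ in $L^2_c$, where they are uniformly bounded and continuous in $\theta$.
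\end{Prop}
{\em Proof.} For $\theta\in[-2\pi,2\pi]^\Z$ let $X_\theta$ be the Hamiltonian vector field of $\sum\theta_na_n$. By \eqref{e:l1} and Cauchy's estimate, $X_\theta$ and its derivative are bounded on the $\de/2$-neighborhood of $\W$, uniformly in $\theta$. On $\W$ its flow preserves $\De$ and is complete. By Gronwall's lemma, its time one map is analytic and bounded on an $r$-neighborhood of $\W$, with $r$ and the bound independent of $\theta$.

Fix a point $w$. By Cauchy's formula, $X_\theta(w)$ is the weak limit of the vectors obtained by truncating $\theta$. We claim that the supremum of $\|X_\theta(w)\|$ over all $\theta$ supported in $\{|n|>N\}$ tends to $0$ as $N\to\infty$. Otherwise there are $\theta^1,\theta^2,\dots$ with disjoint finite supports and $\|X_{\theta^j}(w)\|\ge\ep>0$. The mean of $\|\sum_{j\le k}\pm X_{\theta^j}(w)\|^2$ over all signs is then at least $k\ep^2$, contrary to the uniform bound.

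Thus $X_\theta(w)$ is continuous in $\theta$ for the product topology, uniformly for $w$ in compact sets. By Gronwall's lemma so is the time one map. For finitely supported $\theta$ this map is a composition of commuting $2\pi$-periodic flows. The group law follows by continuity.
\finishproof

\section{Liouville vector field}\label{sec:liouville}
On $\W$ we average the pull-backs of the radial field under the torus action:
\[
Z:=\int_{\T^\infty}\theta^*R\;d\theta .
\]

\begin{Prop}\label{Prop:Z}
$Z$ does not depend on the contours, and so it is a real analytic vector field on $\St$. It has the following properties.
\begin{itemize}
\item[(i)] Its local flow $Z^t$ commutes with translations in $x$, and $(Z^t)^*\Omega=e^t\Omega$.
\item[(ii)] $ZF=F$ for $F=\|u\|^2$ and for every $F\in\La_u$, $u\in\St$. In particular $\|Z^tu\|^2=e^t\|u\|^2$ and $\Per(Z^tu)=e^t\Per(u)$.
\item[(iii)] $Z(u)=u/2+O(\|u\|^2)$ on a complex neighborhood of zero.
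\item[(iv)] If $K\subseteq\St$ is precompact in $L^2$ and $T\ge0$, then the set of all $Z^tu$ with $u\in K$ and $t\le T$, as far as they are defined, is precompact in $L^2$.
\end{itemize}
\end{Prop}
{\em Proof.} By Proposition \ref{Prop:torus}, the fields $\theta^*R$ are analytic and uniformly bounded on a complex neighborhood of $\W$, and they are continuous in $\theta$. So $Z$ is real analytic. It is invariant under $\T^\infty$, hence it commutes with every $X_{a_n}$.

Let $a_n'$ be a second system of local actions, defined on $\W'$, with averaged field $Z'$. On $\W\cap\W'$ the two torus actions commute. By Lemma \ref{Lem:periods} each $a'_m$ is locally a finite integer combination of the $a_n$. So $Z$ commutes with every $X_{a'_m}$ and is invariant under the second action too. Hence $Z$ is the average of $R$ over both actions. By symmetry so is $Z'$, and $Z=Z'$.

Each $\theta^*R$ satisfies ${\mathcal L}_{\theta^*R}\Omega=\Omega$, since $R$ does. Translations are symplectic and preserve $R$ and $\De$. This gives (i). If $F$ is analytic and depends only on the spectrum, then
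\begin{equation}\label{e:mean}
(ZF)(u)=\int_{\T^\infty}(RF)(\theta\cdot u)\,d\theta .
\end{equation}
So $Z\|u\|^2=\|u\|^2$, and $Za_n=a_n$ by Lemma \ref{Lem:periodic}. With Lemma \ref{Lem:periods} this gives (ii). The torus fixes $0$ and $d_0R$ is scalar, which gives (iii).

Finally, \eqref{e:mean} and Lemma \ref{Lem:F} show that for $\ka\ge\max(1,e^T\|u\|^2)$ and $t\le T$,
\[
\Big|\frac d{dt}\big(e^{-t}F_\ka(Z^tu)\big)\Big|\le Ce^t\|u\|^4/\ka .
\]
As $\ka\to\infty$, $F_\ka\to0$ uniformly on $K$, and therefore uniformly on the bounded set in (iv). By Lemma \ref{Lem:F} the Fourier tails tend to zero uniformly on that set, so it is precompact.
\finishproof

\head{Resonances} Call $u$ {\em non-resonant} if $u\in\St$ and no non-zero germ in $\La_u$ vanishes at $u$. Call all other potentials {\em resonant}.

\begin{Lemma}\label{Lem:resonance}
\begin{itemize}
\item[(i)] The resonant potentials form a thin set.
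\item[(ii)] If $u$ is non-resonant, so is $Z^tu$ whenever it is defined.
\item[(iii)] A non-resonant potential has no real eigenvalue. Moreover, let $\beta$ be a simple arc in the open upper half-plane which joins two of its eigenvalues $E\ne E'$ and meets no other one, and suppose that $p(E)=p(E')$ for a branch along $\beta$. Then $\im\int_\beta(p-p(E))\,d\la\ne0$.
\end{itemize}
\end{Lemma}
{\em Proof.} (i) On a ball as in Proposition \ref{Prop:known} (iii), consider the monic polynomial whose roots are the $4N_0+2$ central eigenvalues. Its discriminant is real analytic and vanishes at all non-standard potentials. It is not identically zero, by Proposition \ref{Prop:known} (v). So $L^2\setminus\St$ is thin. Cover $\St$ by countably many balls carrying local actions. In such a ball, $u$ is resonant exactly if it is a zero of a finite integer combination $\sum k_na_n$ that does not vanish identically on the ball.

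(ii) Along an orbit in such a ball these combinations are multiplied by $e^t$. So the set of times at which $Z^tu$ is non-resonant is open and closed.

(iii) Let $u$ be non-resonant. If $\Ga_n$ encloses a real eigenvalue, then by \eqref{e:tail_action} $a_n(u)=0$, while $a_n\ne0$ at nearby potentials with simple spectrum. This is excluded, so the spectrum of $u$ is simple.

The number $\frac4\pi\im\int_\beta(p-p(E))\,d\la$ is a difference of two periods, and it extends to a germ $a\in\La_u$. We must show that this germ is not zero. Up to sign, $a=\frac1{\pi i}\oint_\Ga p\,d\la$, where $\Ga$ consists of a curve closely surrounding $\beta$ and its mirror image, with conjugate branches of $p$.

Suppose that $X_a(u)=0$. By \eqref{e:lax}, $A$ is a periodic solution of $A_x=[U,A]$, so it commutes with $M$. At a simple eigenvalue $M\ne\pm\id$, because $\partial_\la\De\ne0$. There $M$ is a Jordan block, and the traceless matrix $A$ is nilpotent. Thus $\det A_{out}$, which is holomorphic at infinity, has zeroes accumulating there and vanishes identically. Since $M$ has distinct eigenvalues off the spectrum, it follows that $A_{out}=0$. Then $P=2A_{in}$ and $\sin p=-\frac12\tr(MP)$ extend holomorphically to the interior of $\Ga$. But $\sin^2p=1-\De^2/4$ has a simple zero at $E$, a contradiction.
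\finishproof

We record why thin sets are small. A non-zero analytic function $F$ on a ball $B\subseteq L^2$ is non-zero on the convex dense subset $B\cap H^N$. So its zero set is nowhere dense in $H^N$. Given a Gaussian measure with full support, choose a countable subset of its Cameron-Martin space which is dense in $L^2$. Every zero of $F$ lies in one of countably many sets $\{F_1=0,\ \partial_eF_1\ne0\}$, where $e$ is one of these vectors and $F_1$ is an iterated derivative of $F$ along them. Such a set meets each line parallel to $e$ in a countable set, so it has measure zero.

\section{Rigidity near singular spectra}\label{sec:rigidity}
Near a non-standard spectrum the local actions may have monodromy. The next proposition provides a substitute for them.

\begin{Prop}\label{Prop:rigidity}
For every $\si_0\in\Sigma$ there are an open neighborhood $\V\subseteq\Sigma$ and countably many continuous functions $c_\nu:\V\to\R$ with the following properties.
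\begin{itemize}
\item[(i)] If $u\in\St$ and $[u]\in\V$, then $c_\nu([u])\in\Per(u)$.
\item[(ii)] The functions $c_\nu$ separate the points of $\V$.
\item[(iii)] If $\si_0$ is not standard, $[u]\in\V$, and $c_\nu([u])=s\,c_\nu(\si_0)$ for some $s>0$ and all $\nu$, then $u$ is resonant.
\end{itemize}
\end{Prop}
{\em Proof.} Take the disks $D_n$ with $|n|>N_0$, where $N_0$ is large. Add a small disk centered at each of the finitely many remaining eigenvalues of $\si_0$. We arrange that the closed disks are disjoint, that the family is symmetric about $\R$, and that disks with non-real center do not meet $\R$. Let $\G$ be the complement of the open disks. By \eqref{e:tail_q} and Proposition \ref{Prop:known} (ii), we can choose $N_0$, the radii, and then a small ball $\V$ around $\si_0$, so that the following two conditions hold.
\begin{itemize}
\item[(a)] For each disk and each $\si\in\V$, an affine map onto the unit disk takes $q\,d\la^2$, with $q$ as in \eqref{e:q}, to a differential of the kind considered in the Appendix. Here $m=2$ for the disks $D_n$. For the other disks $m$ is the multiplicity of the center as an eigenvalue of $\si_0$.
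\item[(b)] For some $c>0$, every convex combination $\De$ of discriminants from $\V$ satisfies $|\De^2-4|\ge c\,e^{2|\im\la|}$ on $\G$.
\end{itemize}
Let $\De,\De'$ be the discriminants of $\si,\si'\in\V$. By (b), continuation along $\De_s=(1-s)\De+s\De'$ assigns to each value $p$ at a point of $\G$ a value $p'$ for $\si'$, and
\begin{equation}\label{e:p-p'}
p-p'=\int_0^1\frac{\De'-\De}{2\sin p_s}\,ds .
\end{equation}
So $p-p'$ is determined up to sign by the point of $\G$. It is real on $\R$, and it tends to $0$ as $\la\to\infty$ in $\G$.

\head{Definition of the $c_\nu$} We use only the disks with center in the closed upper half-plane. Join $\R$ to the boundary of each disk with non-real center by an arc $\al$. These finitely many arcs are taken disjoint and, apart from their ends, in the interior of $\G_+:=\G\cap\{\im\la\ge0\}$. For a disk with real center let $\al$ be the constant path at the right end of its real diameter. Fix a branch of $p$ along $\al$ for $\si_0$. It determines one for each $\si\in\V$, and at the end of $\al$ we have $p=k\pi+\sqrt q$ with $k$ independent of $\si$. Put
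\[
h:=\im\int(p-k\pi)\,d\la ,
\]
integrating from $\R$ along $\al$ and then along the boundary circle. The Appendix associates with $(q,h)$ finitely many numbers $C_{ij}$. Let the $c_\nu$ be the numbers $\frac4\pi C_{ij}$, for all disks. They are continuous by Lemma \ref{Lem:tree} (i). The values of continuations of $h$ at zeroes of $q$ lie in $\frac\pi4\Per(u)$, so (i) follows from Lemma \ref{Lem:tree} (ii).

\head{Proof of (ii)} Suppose that all $c_\nu$ agree at $\si$ and $\si'$. Lemma \ref{Lem:tree} (iv) gives a continuous subharmonic function $\rho\ge0$ on each disk, equal to $|h-h'|$ near the boundary circle. Note that $d(h-h')=\im((p-p')\,d\la)$.

For a disk with non-real center, a turn around the circle changes $h-h'$ at most by a sign. Since $h-h'$ vanishes at the real end of $\al$, the integral of $\im((p-p')\,d\la)$ along $\al$, around the circle and back along $\al$ is zero. For a disk with real center, the real diameter lies in one leaf of $q$ and in one leaf of $q'$, because $q,q'\ge0$ on it. So $\rho$ is constant on the diameter. It vanishes at the right end, hence on the whole diameter. Therefore the integral of $\im((p-p')\,d\la)$ over the upper semicircle is zero as well.

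Cut $\G_+$ along the arcs $\al$. The result is simply connected. On it fix a branch of $p$ and let $g$ be the primitive of $\im((p-p')\,d\la)$ that vanishes at one real point. By the preceding paragraph, $g$ vanishes on all of $\R\cap\G$. Hence it equals $\pm(h-h')$ along each $\al$, from both sides, and along each circle. So $|g|$ and the functions $\rho$ fit together to a continuous function $\rho\ge0$ on the closed upper half-plane, which vanishes on $\R$. Near each point of $\G_+$ with $\im\la>0$ it is the modulus of a harmonic function. Thus $\rho$ is subharmonic in the open half-plane.

On $\G_+$ we have $|\nabla g|=|p-p'|\to0$ as $\la\to\infty$. Integrating along radial segments, with detours along the circles, we get $\rho=o(|\la|)$ on $\G_+$. By the maximum principle the same holds in the half-disks. The Phragm\'en-Lindel\"of principle now gives $\rho=0$. Hence $p=p'$ on an open set, and $\si=\si'$.

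\head{Proof of (iii)} We may assume $u\in\St$. Some disk is centered at a non-real eigenvalue of $\si_0$ with $m\ge2$ or at a real one with $m\ge4$. For $\si_0$ the function $q$ vanishes only at the center of this disk. The condition on the $C_{ij}$ in Lemma \ref{Lem:tree} (iii) is invariant under scaling. So for $u$, too, all zeroes of $q$ in the disk lie on one leaf.

If the center is not real, two of these simple zeroes are joined by an arc along which $\im(\sqrt q\,d\la)=0$. If the center is real, $u$ has a real eigenvalue. For otherwise the diameter would be a leaf without zeroes, separating each zero from its conjugate. In both cases $u$ is resonant by Lemma \ref{Lem:resonance} (iii).
\finishproof

\section{Scaling flow}\label{sec:flow}
For each $\si_0\in\Sigma$ fix $\V$ and $(c_\nu)$ as in Proposition \ref{Prop:rigidity}. Call a continuous curve $\si(t)$ in $\Sigma$, defined on an interval, a {\em ray} if for each of these neighborhoods all functions $e^{-t}c_\nu(\si(t))$ are locally constant on $\{t\,|\,\si(t)\in\V\}$. Time translates and locally uniform limits of rays are rays.

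\begin{Lemma}\label{Lem:rays}
\begin{itemize}
\item[(i)] For $u\in\St$, the curve $[Z^tu]$ is a ray.
\item[(ii)] Two rays on the same interval which agree at one time coincide.
\item[(iii)] The rays with values in a given compact set are uniformly equicontinuous.
\end{itemize}
\end{Lemma}
{\em Proof.} (i) By Propositions \ref{Prop:rigidity} (i) and \ref{Prop:Z} (ii), the continuous function $e^{-t}c_\nu([Z^tu])$ takes its values in the countable set $\Per(u)$.

(ii) The set of times at which the rays agree is closed. It is open by Proposition \ref{Prop:rigidity} (ii).

(iii) Otherwise there are rays $\si_j$ in the compact set, and times $t_j<t_j'$ with $t_j'-t_j\to0$, such that $\si_j(t_j)$ and $\si_j(t'_j)$ have distance at least $\ep>0$. We may assume $\si_j(t_j)\to\si_0$. Take a closed ball of radius less than $\ep/2$ around $\si_0$ inside its neighborhood $\V$. Let $t_j''\in[t_j,t_j']$ be the first time at which the distance of $\si_j$ from $\si_0$ equals this radius. A limit point $\si_1$ of $\si_j(t_j'')$ is different from $\si_0$ and satisfies $c_\nu(\si_1)=c_\nu(\si_0)$ for all $\nu$. This contradicts Proposition \ref{Prop:rigidity} (ii).
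\finishproof

\begin{Lemma}\label{Lem:complete}
If the maximal orbit $Z^tu$ of $u\in\St$ ends at a finite time $t_*$, then $[Z^tu]$ converges to a non-standard spectrum as $t\to t_*$. This cannot happen if $u$ is non-resonant.
\end{Lemma}
{\em Proof.} By Proposition \ref{Prop:Z} (iv) and Lemma \ref{Lem:rays} (iii), $[Z^tu]$ converges to some $\si_0$, and $Z^tu$ has a limit point $v$ with $[v]=\si_0$. If $v$ were standard, $Z$ would be analytic near $v$ and the orbit could be continued. So $\si_0$ is not standard. For $t$ near $t_*$ we have $c_\nu([Z^tu])=e^{t-t_*}c_\nu(\si_0)$. By Proposition \ref{Prop:rigidity} (iii), $Z^tu$ is resonant, and by Lemma \ref{Lem:resonance} (ii) so is $u$.
\finishproof

\begin{Prop}\label{Prop:flow}
For every $\si\in\Sigma$ there is a unique ray $t\mapsto\psi^t\si$, $t\in\R$, with $\psi^0\si=\si$. The maps $\psi^t$ form a continuous flow on $\Sigma$, and $\psi^t$ multiplies $\|u\|^2$ by $e^t$. For $u\in\St$, the orbit $Z^tu$ is defined on an interval containing $0$ if and only if $\psi^t[u]$ is standard on this interval, and then $[Z^tu]=\psi^t[u]$.
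\end{Prop}
{\em Proof.} Non-resonant potentials are dense, by Lemma \ref{Lem:resonance} (i). Let $(u_j)$ be any sequence of them with $[u_j]\to\si$. It is precompact by Lemma \ref{Lem:proper}. The rays $[Z^tu_j]$ are defined on $\R$. On bounded intervals they lie in a fixed compact set, by Proposition \ref{Prop:Z} (iv), and so they are equicontinuous. By the Arzel\`a-Ascoli theorem and uniqueness, they converge locally uniformly to the unique ray through $\si$. Uniqueness also gives the group law, and the scaling of $\|u\|^2$ passes to the limit.

Let $\si_j\to\si$. Choose non-resonant $u_j$ such that $[Z^tu_j]$ is within $1/j$ of $\psi^t\si_j$ for $|t|\le j$. Then $[u_j]\to\si$, so $\psi^t\si_j\to\psi^t\si$ locally uniformly in $t$. This proves continuity. The last statement follows from Lemmas \ref{Lem:rays} and \ref{Lem:complete}.
\finishproof

\section{Construction of $I$ and $\Phi$}\label{sec:proofs}
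Near zero we take $\Ga_n=\partial D_n$ for all $n$, so that $a_n$ is given by \eqref{e:classical}. Let ${\mathcal F}$ be the Fourier transform. Birkhoff coordinates near zero are known from \cite{KLTZ}. We need a version which linearizes $Z$.

\begin{Lemma}\label{Lem:zero}
For small $r>0$ the limit
\[
\Phi^0(u):=\lim_{t\to\infty}{\mathcal F}\big(e^{t/2}Z^{-t}u\big)
\]
is a real analytic symplectic diffeomorphism from $B:=\{\|u\|<r\}$ onto the ball of radius $r$ in $l^2$. It satisfies $\Phi^0\circ Z^{-t}=e^{-t/2}\Phi^0$ for $t\ge0$, $d_0\Phi^0={\mathcal F}$, and $|\Phi^0_n|^2=a_n$. The map $a=(a_n)$ induces a homeomorphism from $[B]\subseteq\Sigma$ onto $\{b\in l^1_+\,|\,\sum b_n<r^2\}$.
\end{Lemma}
{\em Proof.} By Proposition \ref{Prop:Z} (iii), $w(t)=e^{t/2}Z^{-t}u$ satisfies $\|\dot w\|\le Ce^{-t/2}\|w\|^2$. So $w(t)$ exists for $t\ge0$ and converges, uniformly on a small complex ball. The limit is analytic and equals $u+O(\|u\|^2)$. On real potentials it is symplectic and preserves the norm, since each map $e^{t/2}Z^{-t}$ does. The inverse function theorem gives the first claim, and the relation with $Z^{-t}$ follows from the definition.

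The function $a_n$ vanishes at $0$ and is invariant under translations and under $u\mapsto e^{is}u$. So its Taylor series begins with a diagonal form $\sum_kc_k|\hat u_k|^2$. For $u=\ep e^{2\pi ikx}$ we have $p=-k\pi+\sqrt{(\la+k\pi)^2+\ep^2}$, and therefore $a_n=\ep^2\de_{nk}$. Hence $a_n=|\hat u_n|^2+O(\|u\|^3)$, and
\[
a_n(u)=e^ta_n(Z^{-t}u)\to|\Phi^0_n(u)|^2\qquad\mbox{as}\quad t\to\infty .
\]
Being symplectic, $\Phi^0$ takes the flow of $a_n$ to the rotation of $z_n$. Thus the preimage of each torus $\{|z_n|^2=b_n,\ n\in\Z\}$ lies in one isospectral set. So the continuous map induced by $a$ on $[B]$ has the continuous inverse $b\mapsto[(\Phi^0)^{-1}((\sqrt{b_n})_n)]$.
\finishproof

\noindent{\em Proof of Theorem \ref{Th:actions}.} Define
\[
I(u):=e^t\,a(\psi^{-t}[u])\qquad\mbox{for any $t$ with}\quad e^{-t}\|u\|^2<r^2 .
\]
This does not depend on $t$, since $Za_n=a_n$ on $B$. By Proposition \ref{Prop:flow} and Lemma \ref{Lem:zero}, for each $t$ the map $I$ induces a homeomorphism from $\{[u]\,|\,\|u\|^2<e^tr^2\}$ onto $\{b\in l^1_+\,|\,\sum b_n<e^tr^2\}$. With Lemma \ref{Lem:proper} this proves (A1). Property (A2) holds on $B$, and it extends by scaling.

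Fix $u$. The set $K=\{\psi^{-t}[u]\,|\,t\ge0\}\cup\{[0]\}$ is compact. So there are $N_0$ and a neighborhood of $K$ on which \eqref{e:tail_q} holds. There the integrals \eqref{e:classical} with $|n|>N_0$ are continuous functions, and at standard potentials $v$ their germs belong to $\La_v$. If $v$ is non-resonant and close to $u$, then $[Z^{-t}v]$ stays in this neighborhood for all $t\ge0$. By Proposition \ref{Prop:Z} (ii), $I_n(v)$ equals \eqref{e:classical} for $|n|>N_0$. Letting $v\to u$ gives the same for $u$. By \eqref{e:tail_action}, for large $|n|$ we have $I_n(u)=0$ exactly if $\la_n^+=\la_n^-$. This proves (A3).
\finishproof

\noindent{\em Proof of Theorem \ref{Th:birkhoff}.} Let $\OO$ be the set of all $u\in\St$ for which $Z^{-t}u$ is defined for all $t\ge0$. Equivalently, the backward orbit of $u$ reaches $B$. So $\OO$ is open. By Proposition \ref{Prop:flow} it is a union of isospectral sets. It contains all non-resonant potentials, by Lemma \ref{Lem:complete}, so its complement is thin. Suppose that the $I_n(u)$ are rationally independent, and write $\psi^{-t}[u]=[v]$ with $v\in B$. By Lemma \ref{Lem:periods}, $v$ is non-resonant. Hence the whole ray through $[u]$ is standard, and $u\in\OO$.

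For $u\in\OO$ and large $t$ put
\[
\Phi(u):=e^{t/2}\,\Phi^0(Z^{-t}u).
\]
By Lemma \ref{Lem:zero} and Proposition \ref{Prop:Z} (i), this is independent of $t$. It defines an injective, real analytic, symplectic local diffeomorphism which satisfies (B1). Its image is star-shaped, because $\Phi\circ Z^{-t}=e^{-t/2}\Phi$. In particular $\OO$ is connected.

Let $u\in\OO$ and let $z\in l^2$ satisfy $|z_n|^2=I_n(u)$ for all $n$. For large $t$, the potential $v=(\Phi^0)^{-1}(e^{-t/2}z)$ has the spectrum $\psi^{-t}[u]$. By Proposition \ref{Prop:flow}, $Z^tv$ is defined, and $\Phi(Z^tv)=z$. So the image of $\Phi$ is $\OO'$. As $I$ is onto, $\OO'$ contains every $z$ with rationally independent $|z_n|^2$, and it is dense.

Let $T_s$ denote translation by $s$ on $L^2$, and also multiplication by $(e^{2\pi ins})_n$ on $l^2$. By Proposition \ref{Prop:Z} (i), $\Phi\circ T_s=T_s\circ\Phi$. A vector belongs to $H^N$, respectively $h^N$, exactly if its orbit under $T_s$ is of class $C^N$. Hence $\Phi(\OO\cap H^N)=\OO'\cap h^N$. Differentiating $N$ times at $s=0$ expresses $((2\pi in)^N\Phi_n(u))_n$ as a finite linear combination of terms
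\[
d^k_u\Phi(\partial_x^{j_1}u,\dots,\partial_x^{j_k}u),\qquad j_1+\dots+j_k=N .
\]
Each of these is a real analytic map $\OO\cap H^N\to l^2$. The same argument applies to $\Phi^{-1}$. This proves (B2).

The function ${\mathcal H}=H\circ\Phi^{-1}$ on $\OO'\cap h^1$ is invariant under rotations of the $z_n$. Indeed, this holds at rapidly decreasing $z$, which correspond to smooth potentials, and these are dense. Hence $\partial{\mathcal H}/\partial\bar z_n=\omega_nz_n$ with $\omega_n$ real and constant on each torus. Since $\Phi$ is symplectic, (B3) follows for initial values in $H^2$. In general, the flow of \eqref{e:nls} preserves $\OO$ and $I$. Transported to $\OO'$, it commutes with all rotations on $\OO'\cap h^2$, and by continuity it does so everywhere. So on each torus it is the translation by a continuous one-parameter subgroup. This proves (B3).
\finishproof

\section{Appendix: Quadratic differentials on a disk}
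Here we prove the lemma used in Section \ref{sec:rigidity}. Let $\DD$ be the closed unit disk, $m\ge1$, and $q_0=cz^m$ with $c\ne0$. We consider differentials $q\,dz^2$, where $q$ is holomorphic on $\{|z|<2\}$ and $\sup|q-q_0|<\ep_m|c|$. The constant $\ep_m>0$ is small and depends only on $m$. Then $q$ has $m$ zeroes in $\DD$, all in $\{|z|<1/2\}$. Near $z=1$ take the branch of $\sqrt q$ close to a fixed branch of $\sqrt{q_0}$. Let $h$ be a primitive of $\im(\sqrt q\,dz)$, continued along the circle $z=e^{i\vartheta}$, $\vartheta\in\R$.

For $q=q_0$,
\[
h=\frac{2|c|^{1/2}}{m+2}\,|z|^{\frac{m+2}2}\sin\Big(\frac{m+2}2\,\vartheta+\mbox{const}\Big)+\mbox{const}.
\]
Therefore, for small $\ep_m$, the function $\vartheta\mapsto h$ has exactly $m+2$ critical points per turn. They are non-degenerate and depend continuously on $q$. Let $\vartheta_1<\dots<\vartheta_{m+2}$ be consecutive ones, where $\vartheta_1$ is a maximum. Put
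\[
\vartheta_{m+3}:=\vartheta_1+2\pi,\qquad b_i:=e^{i\vartheta_i},\qquad h_i:=(-1)^{i-1}h(\vartheta_i).
\]
The radial derivative of $(-1)^{i-1}h$ at $b_i$ is positive. So $b_i$ is a strict local extremum of $h$ on $\DD$.

\head{The tree of $q$} The local level sets of $\im\int\sqrt q\,dz$ partition $\DD$ into connected {\em leaves}. A leaf is {\em critical} if it contains a zero of $q$. Each $b_i$ is a leaf, and at all other boundary points the leaves cross the circle transversally. A holomorphic quadratic differential on a disk has no closed polygons of trajectories, and each trajectory ray tends to a zero or to the boundary (\cite[\S14]{St}). So a critical leaf is a finite tree with at least three ends, all on the circle. The remaining leaves, other than the $b_i$, are {\em regular} arcs. Each of them separates $\DD$ and has a neighborhood filled by parallel arcs.

It follows that the space of leaves, with the length element $|\im(\sqrt q\,dz)|$, is a finite metric tree $(T,d)$, cf.\ \cite{HM,Wo}. Its ends are $b_1,\dots,b_{m+2}$, and its branch points are the critical leaves. Let $f:\DD\to T$ be the projection. Near a point which is not a zero of $q$, $f$ is a primitive of $\im(\sqrt q\,dz)$ followed by a unit speed geodesic of $T$. The boundary arc $[\vartheta_i,\vartheta_{i+1}]$ is mapped locally injectively. Hence it is mapped isometrically, for the length $|dh|$, onto the geodesic from $b_i$ to $b_{i+1}$. Define
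\[
C_{ij}:=h_i+h_j-d(b_i,b_j),\qquad1\le i<j\le m+2 .
\]

\begin{Lemma}\label{Lem:tree}
\begin{itemize}
\item[(i)] The $C_{ij}$ depend continuously on $(q,h)$.
\item[(ii)] The $C_{ij}$ lie in the additive group $\Pi$ generated by the values which continuations of $h$ in $\DD$ take at zeroes of $q$.
\item[(iii)] All zeroes of $q$ in $\DD$ lie on one leaf if and only if $C_{ij}=y_i+y_j$ for some real numbers $y_i$.
\item[(iv)] Suppose that $(q,h)$ and $(q',h')$ belong to the same $q_0$ and have the same $C_{ij}$. Then there is a continuous function $\rho\ge0$ on $\DD$, subharmonic in the interior, which near the circle equals $|h-h'|$ for every continuation along the circle. It is constant on the intersection of a leaf of $q$ with a leaf of $q'$.
\end{itemize}
\end{Lemma}
{\em Proof.} (i) The $h_i$ are continuous. Each regular leaf has two ends on the circle, so
\[
d(b_i,b_j)=\frac12\int_{\partial\DD}\chi_{ij}\,|\im(\sqrt q\,dz)| ,
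\]
where $\chi_{ij}(z)=1$ if the leaf through $z$ is regular and separates $b_i$ from $b_j$, and $\chi_{ij}(z)=0$ otherwise. For given $q$, all but finitely many $z$ lie on regular leaves. Such a leaf is compact, avoids the zeroes and is transversal to the circle. So its second end depends continuously on $q$, and $\chi_{ij}(z)$ does not change under small perturbations of $q$. Dominated convergence gives (i).

(ii) If a point of the circle lies on a critical leaf, then $h\in\Pi$ there, as one sees by following the leaf to a zero. Every edge of $T$ is traversed by one of the boundary arcs. So an edge between two branch points has length in $\Pi$, and the edge ending at $b_i$ has length in $h_i+\Pi$. Add these lengths along the geodesic from $b_i$ to $b_j$.

(iii) The condition says that $d(b_i,b_j)=e_i+e_j$ for some numbers $e_i$. This holds if $T$ has only one branch point. Suppose that an edge joins two branch points. Choose two ends $b_i,b_j$ on one side of it and two ends $b_k,b_l$ on the other. Then $d(b_i,b_j)+d(b_k,b_l)<d(b_i,b_k)+d(b_j,b_l)$, and the condition fails.

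(iv) Prolong the edge of $T$ ending at $b_i$ to an infinite half-line. On it introduce the {\em height}, which equals $h_i$ at $b_i$ and increases outwards at unit speed. The points of large height $s$ on the $i$-th and $j$-th half-lines have distance $2s-C_{ij}$. A finite metric tree is determined by the distances between its ends. Hence the prolonged trees of $q$ and $q'$ can be identified by an isometry which respects the half-lines and their heights. Put
\[
\rho:=d(f,f').
\]
This function is continuous, and it is constant where both $f$ and $f'$ are. In a tree, the distance between points on two geodesics is a convex function of the two parameters. So away from the zeroes of $qq'$, $\rho$ is locally a convex function of two harmonic functions, and it is subharmonic. By continuity the finitely many zeroes are removable.

Let $\ell_i$ be the complete geodesic containing the half-lines $i$ and $i+1$ (indices modulo $m+2$), parametrized by the height of the $i$-th one. Near the arc $[\vartheta_i,\vartheta_{i+1}]$ we have
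\[
f=\ell_i\big((-1)^{i-1}h\big).
\]
This identity persists on the leaves that form the edges ending at $b_i$ and $b_{i+1}$. For small $\ep_m$ these leaves fill fixed neighborhoods of the corresponding points for $q_0$. So the identity holds near the $i$-th closed boundary arc of $q_0$. The same is true for $f'$ and $h'$, with the same $\ell_i$. Hence $\rho=|h-h'|$ near each of these $m+2$ arcs. In particular the harmonic function $h-h'$ has the same modulus before and after a full turn. It therefore changes at most by a sign, and $\rho=|h-h'|$ for every continuation.
\finishproof

\end{document}
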